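# Categorification of the internal braid group action in symmetrizable type: invertibility and braid relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every symmetrizable Kac–Moody algebra, we lift Lusztig's automorphisms to 2-autoequivalences of the bounded homotopy category of the categorified quantum group, and we show that they satisfy the braid relations. This proves a conjecture of Abram, Lamberto-Egan, Lauda and Rose.

## 1. Introduction

The braid group of a Kac–Moody algebra $\mathfrak g$ acts on integrable modules of the quantum group $\dot{\mathbf U}$ by operators $\mathsf t'_{i,1}$. It also acts on $\dot{\mathbf U}$ itself by automorphisms $T'_{i,1}$, and the two actions are related by
$$T'_{i,1}(u)\,\mathsf t'_{i,1}=\mathsf t'_{i,1}\,u. \tag{1.1}$$
The algebra $\dot{\mathbf U}$ is categorified by the 2-category $\dot{\mathcal U}_Q$ of Khovanov–Lauda and Rouquier [KL3, R2]. Chuang and Rouquier lifted $\mathsf t'_{i,1}$ to an infinite complex $\tau_i$, the *Rickard complex* [CR]. Since the formulas for $T'_{i,1}$ are finite alternating sums, its lift should act on the homotopy category $\mathsf{Com}(\dot{\mathcal U}_Q)$ of *bounded* complexes.

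For simply-laced $\mathfrak g$, Abram, Lamberto-Egan, Lauda and Rose [ALLR] constructed 2-functors $\mathcal T'_{i,+1}\colon\dot{\mathcal U}_Q\to\mathsf{Com}(\dot{\mathcal U}_Q)$ by checking each defining relation. They conjectured that these extend to autoequivalences of $\mathsf{Com}(\dot{\mathcal U}_Q)$ satisfying the braid relations. We prove this, with no simply-laced hypothesis.

### 1.1. Categorifying $T'_{i,1}$ and its inverse

Our 2-functors are graded and linear, and preserve composition up to coherent isomorphism. The symbol $\clubsuit$ marks homological degree zero.

**Theorem 1.1.** *Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra, $\Bbbk$ any field, and $Q$ any choice of homogeneous KLR polynomials. For each node $i$ there is a 2-autoequivalence $\mathcal T_i$ of $\mathsf{Com}(\dot{\mathcal U}_Q)$, exact on Hom-categories and sending $\lambda$ to $s_i\lambda$, with the following properties.*

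1. *It induces $T'_{i,1}$ on the Grothendieck group.*
2. *For $j\ne i$ and $m=-a_{ij}$,*
$$\mathcal T_i(E_i1_\lambda)\cong F_i1_{s_i\lambda}\langle-d_i(2+\lambda_i)\rangle[1],\qquad \mathcal T_i(F_i1_\lambda)\cong E_i1_{s_i\lambda}\langle d_i\lambda_i\rangle[-1],$$
$$\mathcal T_i(E_j)\cong\big(\clubsuit\,E_jE_i^{(m)}\to E_iE_jE_i^{(m-1)}\langle d_i\rangle\to\cdots\to E_i^{(m)}E_j\langle md_i\rangle\big),$$
$$\mathcal T_i(F_j)\cong\big(F_jF_i^{(m)}\langle-md_i\rangle\to\cdots\to F_i^{(m-1)}F_jF_i\langle-d_i\rangle\to\clubsuit\,F_i^{(m)}F_j\big).$$
3. *If $s_is_j$ has finite order $h$, then $\mathcal T_i\mathcal T_j\cdots\cong\mathcal T_j\mathcal T_i\cdots$ as 2-functors, with $h$ factors on each side.*
4. *If $\mathfrak g$ is simply-laced, the restriction of $\mathcal T_i$ to $\dot{\mathcal U}_Q$ is isomorphic to the 2-functor $\mathcal T'_{i,+1}$ of [ALLR].*

In finite type we also show that the isomorphisms in (3) can be chosen coherently (Proposition 6.3). We do not claim this refinement in infinite type.

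### 1.2. Braid relations for Rickard complexes

We embed $\mathsf{Com}(\dot{\mathcal U}_Q)$ in a completion $\widehat{\mathcal K}$ in which $\tau_i$ is invertible, and define $\mathcal T_i$ by conjugation.

**Theorem 1.2.** *In $\widehat{\mathcal K}$ there are isomorphisms $\tau_iX\cong\mathcal T_i(X)\tau_i$, natural in $X$ and compatible with composition. Moreover, $\tau_i\tau_j\cdots\cong\tau_j\tau_i\cdots$, with $h$ factors on each side. In particular, the Rickard complexes satisfy all braid relations, including those of types $B_2$ and $G_2$, on every integrable 2-representation.*

In simply-laced type, a natural isomorphism of the first kind was announced in [ALLR].

### 1.3. Earlier work

The closest results besides [ALLR] are also simply-laced. Cautis and Kamnitzer [CK] commuted $\tau_i$ past generating 1-morphisms in integrable 2-representations, and deduced the braid relations. Section 6.2 follows their strategy. Vera [V2] proved that $\tau_i$ is invertible and that it exchanges $E_i$ and $F_i$. McNamara [Mc] used Vera's theorem to define $\mathcal T_i$ by conjugation in simply-laced type, taking the rank two computations from [ALLR, CK].

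In general type, reflection functors on the negative half were constructed in [KKOP, Mu]. Murata [Mu] proves their braid relations, and describes the problem for the whole homotopy category as open.

Our main step is to compute $\tau_iF_j\tau_i^{-1}$ for arbitrary $a_{ij}$, by an orthogonality argument. It draws on several existing ideas:

- we treat $F_j$ like one of Webster's red strands [W1];
- shifted Rickard complexes come from [Ca, HRW], which contain versions of Propositions 5.2 and 5.3 in integrable settings;
- resolutions like those of Lemma 5.5 appear in [V1];
- approximation by integrable quotients was used for $\mathfrak{sl}_2$ in [BL, V2].

The main theorem of [ALLR] is used only to prove Theorem 1.1(4).

## 2. The quantum group and its braid symmetries

Fix a generalized Cartan matrix $(a_{ij})_{i,j\in I}$, with $I$ finite, and positive integers $d_i$ with $d_ia_{ij}=d_ja_{ji}$. As usual, the simple roots are linearly independent, and so are the simple coroots $h_i$. Put $\lambda_i=\langle h_i,\lambda\rangle$ and $q_i=q^{d_i}$.

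By [CKM, Lemma 6.1.1], on an integrable module we have
$$\mathsf t'_{i,1}1_\lambda=\sum_{a-b=\lambda_i}(-q_i)^bF_i^{(a)}E_i^{(b)}1_\lambda. \tag{2.1}$$
Equation (1.1) is [Lu, 37.1.2]. For $j\neq i$ and $0\le r\le m=-a_{ij}$, put
$$y_r=\sum_{p=0}^r(-1)^pq_i^{-p(m-r+1)}F_i^{(r-p)}F_jF_i^{(p)},$$
and let $y'_r$ be the same sum with each monomial reversed. By [Lu, 37.1.3, 37.2.5],
$$T'_{i,1}(F_i1_\lambda)=-q_i^{\lambda_i}E_i1_{s_i\lambda},\qquad T'_{i,1}(y'_r)=y_{m-r}. \tag{2.2}$$

## 3. The categorified quantum group and a completion

### 3.1. The 2-category $\dot{\mathcal U}$

Let $\dot{\mathcal U}=\dot{\mathcal U}_Q$ be the Karoubi envelope of the cyclic 2-category of [BHLW]. A *word* is a composite of generators $E_i,F_i$. A 2-morphism of degree $e$ is a map $X\to Y\langle e\rangle$, and $\mathrm{HOM}$ denotes the space of maps of all degrees. We use the following facts.

**(U1)** The 1-morphisms $E_i$ and $F_i$ are biadjoint up to shift, and isotopic diagrams are equal. The cup and cap between $1_\lambda$ and $F_iE_i1_\lambda$ have degree $d_i(1+\lambda_i)$. For $E_iF_i1_\lambda$ the degree is $d_i(1-\lambda_i)$.

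For $i\neq j$, the sideways crossings are inverse isomorphisms $E_iF_j\cong F_jE_i$. Parallel strands satisfy the KLR relations. In particular, a double $ij$-crossing equals the homogeneous polynomial $Q_{ij}$ in the dots, where $Q_{ij}(u,0)\in\Bbbk^\times u^{-a_{ij}}$.

**(U2) Basis theorem.** Let $X,Y$ be words. For each matching of their endpoints compatible with labels and orientations, choose a *minimal* diagram, in which no strand crosses itself and no two strands cross twice. Choose a point on each strand. These diagrams, with any numbers of dots at the chosen points, form a basis of $\mathrm{HOM}(X,Y)$ over the polynomial ring $\Pi$ of positive degree bubbles in the rightmost region.

Spanning is proved in [KL3], by an argument valid over any commutative ring. Independence is [W2, Theorem A] when the $d_i$ are invertible. It follows over every field: take the universal parameter ring over $\mathbb Z$, check independence after tensoring with $\mathbb Q$, and specialize.

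Consequently $\dot{\mathcal U}$ is Krull–Schmidt, and $K_0(\dot{\mathcal U})$ is the integral form of $\dot{\mathbf U}$, with $q=\langle1\rangle$ [KL3]. Maps between words in the $F$'s are KLR diagrams with coefficients in $\Pi$. Maps between words in $E_i,F_i$ are obtained from those for $\mathfrak{sl}_2$ by multiplying degrees by $d_i$ and adjoining bubbles with other labels.

### 3.2. Divided powers

Write $E=E_i$, $F=F_i$ and $n=\lambda_i$. Divided powers with negative exponent are zero. Facts (U3) and (U4) are in [La, KLMS], and (U5) is in [KL2].

**(U3)** There are associative *merges* $F^{(a)}F^{(b)}\to F^{(a+b)}$ and coassociative *splits* in the opposite direction, both of degree $-abd_i$. Each freely generates its HOM space over $\Pi[x_1,\dots,x_{a+b}]^{S_a\times S_b}$. For $a,b>0$, a split followed by a merge is zero.

If $a+b=c+e$, the lowest degree part of $\mathrm{HOM}(F^{(a)}F^{(b)},F^{(c)}F^{(e)})$ is the line spanned by a merge followed by a split. For $(c,e)=(b,a)$, this composite is the crossing.

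Let $P(b,a)$ be the set of partitions with at most $b$ rows and $a$ columns. The merges preceded by Schur polynomials $\mathrm S_\nu$ on $F^{(b)}$, for $\nu\in P(b,a)$, give an isomorphism from $F^{(a)}F^{(b)}$ to a sum of shifts of $F^{(a+b)}$. The same statements hold for $E$.

**(U4)** With quantum binomials in $q_i$ as graded multiplicities,
$$E^{(b)}F^{(a)}1_\lambda\cong\bigoplus_t{n-a+b\brack t}F^{(a-t)}E^{(b-t)}1_\lambda\qquad(n\ge a-b),$$
$$F^{(a)}E^{(b)}1_\lambda\cong\bigoplus_t{a-b-n\brack t}E^{(b-t)}F^{(a-t)}1_\lambda\qquad(n\le a-b).$$
The 1-morphisms on the right are indecomposable. They are distinct up to shift, apart from the identification when $n=a-b$. Maps between them have non-negative degree, and those of degree zero are scalars on isomorphic objects and vanish otherwise.

**(U5)** For $m=-a_{ij}$, the 1-morphism $F^{(m+1)}F_j$ is a summand of $\bigoplus_{p\le m}F^{(p)}F_jF^{(m+1-p)}$. The same holds for the $E$'s.

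### 3.3. Complexes

Put $\mathcal K=\mathsf{Com}(\dot{\mathcal U})$. Its Hom-categories are Krull–Schmidt. Every bounded complex has bounded adjoints, obtained termwise. We write $X\approx Y$ if $X$ is homotopy equivalent to some $Y\langle e\rangle$, with no homological shift. We write $\mathrm{HOM}^*$ for homotopy classes of maps of all internal and homological degrees.

For $Y$ indecomposable, put $G_Y(Z)=\mathrm{HOM}(Z,Y)/\mathrm{rad}$, where $\mathrm{rad}$ is the radical of the category.

**Lemma 3.1.** *A possibly unbounded complex $K$ is contractible if $G_Y(K)$ is acyclic for all $Y$.*

*Proof.* The complex is contractible modulo the radical. Lift a contraction to a map $H$. The null-homotopic chain map $\mathsf dH+H\mathsf d$ is the identity modulo the radical, so it is invertible. ∎

### 3.4. Integrable quotients

A 2-representation is *integrable* if each object is killed by large powers of every $E_k$ and $F_k$. For $N\geq 1$, let $\mathcal I_N$ be the ideal of $\dot{\mathcal U}1_\lambda$ spanned by maps that factor through some $ZE_k^N1_\lambda$ or $ZF_k^N1_\lambda$, with $k$ and $Z$ arbitrary. The quotient $\mathcal V_N=\mathcal V_N^\lambda$ is a Krull–Schmidt 2-representation.

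**Lemma 3.2.** *The 2-representation $\mathcal V_N$ is integrable. For fixed $X,Y$, the degree zero part of $\mathcal I_N(X,Y)$ vanishes for $N\gg0$.*

*Proof.* Let $L$ be a generator. By (U1), (U4) and (U5), there is a constant $c$ such that, for $p\geq c$, the composite $E_k^pL$ is a summand of some $ZE_k^{p-c}$. The same holds for $F_k^p$. Integrability follows by induction on the length of a word.

For the second claim we may take $X,Y$ to be words, provided we treat an arbitrary fixed degree. Let $\eta\colon1_\lambda\to F_k^NE_k^N1_\lambda$ be the nested cups and $\varepsilon$ the nested caps. By adjunction, the maps factoring through some $ZE_k^N$ form the image of
$$\mathrm{HOM}(XF_k^NE_k^N,Y)\xrightarrow{\ -\circ X\eta\ }\mathrm{HOM}(X,Y). \tag{3.1}$$
Each has the form $Y\varepsilon\circ gE_k^N\circ X\eta$ with $g\colon XF_k^N\to YF_k^N$. Both $\eta$ and $\varepsilon$ have degree $d_kN(N+\lambda_k)$.

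A minimal diagram for $g$ has $N+O(1)$ strands, all but $O(1)$ of them labelled $k$. It can be drawn with $O(1)$ cups and caps, each of degree $O(N)$. Thus $\deg g\ge-d_kN^2-O(N)$, and the composite has degree at least $d_kN^2-O(N)$. The same estimate applies to $F_k^N$. ∎

### 3.5. The 2-category $\widehat{\mathcal K}$

Call a family $(X_s)$ of 1-morphisms $\lambda\to\mu$ *locally finite* if, for each $N$, only finitely many $X_s$ are nonzero in $\mathcal V_N$. A map $(X_s)\to(Y_t)$ is an arbitrary matrix of degree zero maps. By Lemma 3.2, each entry of a matrix product is a finite sum, and
$$\mathrm{Hom}\big((X_s),(Y_t)\big)=\varprojlim_N\mathrm{Hom}_{\mathcal V_N}\Big(\bigoplus X_s,\bigoplus Y_t\Big). \tag{3.2}$$

The composite $(X_sY_t)$ of two locally finite families is locally finite. Indeed, only finitely many $Y_t$ survive in $\mathcal V_N$. There they are killed by all $E_k^{N'}$ and $F_k^{N'}$, for some $N'$, and hence by every $X_s$ that vanishes in $\mathcal V_{N'}$.

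Let $\widehat{\mathcal K}$ be the homotopy 2-category of complexes whose terms, taken together over all homological degrees, form a locally finite family. It contains $\mathcal K$ fully. It acts on the bounded homotopy category $K^b(\mathcal V)$ of every integrable 2-representation, because evaluation at any object of $\mathcal V$ factors through some $\mathcal V_N$.

**Lemma 3.3.** *A map in $\widehat{\mathcal K}$ is invertible if it is invertible in every $K^b(\mathcal V_N)$.*

*Proof.* By (3.2), the endomorphism complex of its cone is an inverse limit of acyclic complexes along surjections. It is therefore acyclic. ∎

## 4. Defining the operator $\mathcal T_i$

Fix $i$, and keep the notation $E,F,n$.

### 4.1. Shifted Rickard complexes

For $\ell\in\mathbb Z$, let $\Theta_\ell1_\lambda$ be the complex whose term in homological degree $b$ is
$$F^{(a)}E^{(b)}1_\lambda\langle b(1-\ell)d_i\rangle,\qquad a=b+n+\ell.$$
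The differential $\mathsf d$ inserts a cup $1\to FE$ in the middle and merges on both sides. It has degree $(1+n+2b-a-b)d_i=(1-\ell)d_i$. After an isotopy, $\mathsf d^2$ contains a split followed by a merge, so $\mathsf d^2=0$. These complexes lie in $\widehat{\mathcal K}$. The Rickard complex is $\tau=\tau_i=\Theta_0$.

**Lemma 4.1.** *The differential between consecutive nonzero terms of $\Theta_\ell$ is nonzero. For $\ell=0$, it spans the degree zero maps between those terms.*

*Proof.* Compose $\mathsf d$ with the full merges from $F^aE^b$ and the full splits to $F^{a+1}E^{b+1}$. The result is a cup followed by the two longest permutations. This diagram is minimal, hence nonzero.

Now let $\ell=0$. By (U4) and adjunction, up to shift,
$$\mathrm{HOM}(F^{(a)}E^{(b)},F^{(a+1)}E^{(b+1)})\cong\mathrm{HOM}(E^{(b)}F^{(a)},F^{(a+1)}E^{(b+1)})\cong\mathrm{HOM}(F^{(a)}F^{(b+1)},F^{(b)}F^{(a+1)}).$$
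The lowest degree part is a line, by (U3). By (U2) and (U4), its degree in the first space is a positive multiple of $d_i$. Hence it contains $\mathsf d$. ∎

### 4.2. Conjugation

We use the following theorem of Chuang and Rouquier ([CR, Theorem 6.4], [R2, Theorem 5.18]; see also [V2]): *on an integrable, idempotent complete 2-representation $\mathcal V$, the complex $\tau$ induces equivalences $K^b(\mathcal V_\lambda)\to K^b(\mathcal V_{s_i\lambda})$.* They state it for the adjoint complex, which is equivalent.

**Proposition 4.2.** *The complex $\tau$ is invertible in $\widehat{\mathcal K}$.*

*Proof.* The termwise right adjoint $\tau^\vee$ is locally finite. The signed sums of the termwise units and counits make it right adjoint to $\tau$ in $\widehat{\mathcal K}$. Since $\tau$ acts on $K^b(\mathcal V_N)$ by an equivalence, the unit and counit act invertibly there. Evaluate them at the object $1_\lambda$ and apply Lemma 3.3. ∎

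**Definition 4.3.** Put $\mathcal T_i(X)=\tau_iX\tau_i^{-1}$.

This is an exact 2-autoequivalence of $\widehat{\mathcal K}$, and it satisfies the first assertion of Theorem 1.2 by construction.

### 4.3. The complexes $C_r$ and $D_r$

Fix $j\ne i$ and $0\le r\le m=-a_{ij}$. Define
$$C_r=\big(F_jF^{(r)}\to\cdots\to F^{(r-1)}F_jF\to\clubsuit\,F^{(r)}F_j\big),$$
with the term in degree $-p$ shifted by $\langle-p(m-r+1)d_i\rangle$. The differential splits one strand off the right factor, crosses it past $F_j$, and merges it into the left factor. Its square is zero by (U3). Let
$$D_r=\big(F^{(r)}F_j\to\cdots\to\clubsuit\,F_jF^{(r)}\big)$$
be its left–right mirror image. Then $[C_r]=y_r$, $[D_r]=y_r'$ and $C_0=D_0=F_j$.

## 5. Proof that $\mathcal T_i^{\pm1}$ preserve bounded complexes

Let $\mathcal A$ be the closure of the words in $E,F$ under sums, shifts and summands. Define $\mathcal M$ in the same way from the words in $E,F$ and exactly one $F_j$. By (U1), (U4) and (U5):

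$(*)$ Every object of $\mathcal A$ is a summand of a sum of shifts of words $F^aE^b$. Every object of $\mathcal M$ is a summand of a sum of objects $F^{(s)}F_jX$ with $s\le m$ and $X\in\mathcal A$.

We suppress overall internal shifts until Section 5.6.

### 5.1. Removing a $j$-strand

For $Y\in\mathcal A1_\lambda$ and $M\in\mathcal M1_\lambda$, define contravariant functors of $X\in\mathcal A1_\lambda$ by
$$\mathsf h(Y)(X)=\mathrm{HOM}(X,Y),\qquad\mathsf R_s(M)(X)=\mathrm{HOM}(F^{(s)}F_jX,M).$$
We apply $\mathsf h$ and $\mathsf R_s$ termwise to complexes. By adjunction, $\mathsf R_s(M)\cong\mathsf R_0(E^{(s)}M)$. Let $z$ be the dot on $F_j$.

**Lemma 5.1.** *Each $\mathsf R_s(M)$ is a projective functor. Crossing the $j$-strand past all the others gives a chain map $\chi\colon F_j\Theta_{\ell+m}\to\Theta_\ell F_j$, and $fz^k\mapsto\chi\circ(z^kf)$ is an isomorphism*
$$\mathsf h(\Theta_{\ell+m})[z]\cong\mathsf R_0(\Theta_\ell F_j).$$

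*Proof.* Let $X,Y$ be words in $E,F$, and take a minimal diagram $X\to F^aY$. Add a $j$-strand on the left, and let it cross the first $a$ strands at the top. These strands are distinct, because their top endpoints have the same orientation. So the new diagram is minimal. By (U2) we obtain
$$\mathsf h(F^aY)[z]\cong\mathsf R_0(F^aF_jY).$$
Together with $(*)$, this proves projectivity.

Now take $Y=E^b$ and compose with $F_jE^b\cong E^bF_j$. The resulting crossing $F_jF^aE^b\to F^aE^bF_j$ commutes with both nilHecke actions, since the KLR relations involved have no correction terms. It therefore passes to divided powers and commutes with merges. It commutes with the cup $1\to FE$, because the bigon that arises is a composite of inverse sideways crossings. Finally, $F_j$ raises $\lambda_i$ by $m$, which accounts for the index $\ell+m$. ∎

### 5.2. Simplifying the shifted Rickard complexes

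It suffices to prove the next two propositions for $\mathfrak{sl}_2$. Write $X_b=F^{(a)}E^{(b)}1_\lambda$ for the terms of $\Theta_\ell$.

**Proposition 5.2.** *For $\ell>0$, the complex $\Theta_\ell$ is contractible.*

*Proof.* Let $\ell=1$ and $Z_b=E^{(b)}F^{(a)}1_\lambda$. By (U4), $X_b\cong Z_b\oplus Z_{b-1}$, and every degree zero map $X_b\to X_{b+1}$ is a scalar on the common summand $Z_b$. For $\mathsf d$ this scalar is nonzero, by Lemma 4.1. So $\Theta_1$ is contractible.

Suppose that $\Theta_\ell$ is contractible in all weights. Apply Lemma 5.1 to $\mathfrak{sl}_3$, where $m=1$. It shows that $\mathsf h(\Theta_{\ell+1})$ is contractible, so $\Theta_{\ell+1}$ is contractible for $\mathfrak{sl}_3$ by Yoneda's lemma. By (U2), setting the positive degree $j$-bubbles to zero gives a contraction for $\mathfrak{sl}_2$. ∎

**Proposition 5.3.** *For $\ell\le0$, the complex $E\Theta_\ell$ is homotopy equivalent to a sum of $1-\ell$ internal shifts of $\Theta_{\ell-1}$.*

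*Proof.* The terms $Y_b=F^{(a-1)}E^{(b)}1_\lambda$ of $\Theta_{\ell-1}$ are indecomposable or zero. By (U3) and (U4),
$$EX_b\cong[b+1]\,Y_{b+1}\oplus[b-\ell+1]\,Y_b. \tag{5.1}$$
Let $x$ be the dot on the leftmost $E$. Let $\kappa\colon Y_b\to EX_b$ insert a cup $1\to EF$ on the left and merge. This is a chain map, by associativity. We claim that the maps $x^k\kappa$, for $0\le k\le-\ell$, together give the equivalence.

By Lemma 3.1 we may check this after applying $G_{Y_b}$, with $Y_b\neq 0$. By (5.1), the complex $G_{Y_b}(E\Theta_\ell)$ has just two terms,
$$V=G_{Y_b}(EX_b)\longrightarrow W=G_{Y_b}(EX_{b-1}),$$
of dimensions $b-\ell+1$ and $b$. Its differential is $\Bbbk[x]$-linear.

The space $V$ comes from maps $EF^{(a)}\to F^{(a-1)}$. Let $\rho$ be the split followed by the cap. By adjunction and (U3), these maps are spanned by the $\rho x^k$ followed by endomorphisms of $F^{(a-1)}$. Hence $V\cong\Bbbk[x]/(x^{b-\ell+1})$, generated by $\rho$. Likewise its dual, the space of maps $Y_b\to EX_b$ modulo the radical, is generated by $\kappa$. So $\rho x^k\kappa$ is invertible for $k=b-\ell$. For other $k$ it is radical, for degree reasons.

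Suppose $b\geq 1$. The image of $\rho$ in $W$ is the sideways crossing
$$\varsigma\colon EF^{(a-1)}\to F^{(a-1)}E$$
followed by the merge $EE^{(b-1)}\to E^{(b)}$. The map $\varsigma$ has degree zero. By adjunction and (U3), it spans the lowest degree part of its HOM space. It is therefore a nonzero multiple of the projection in (U4).

Dots slide through $\varsigma$ modulo maps that factor through $F^{a-2}$, and these contribute zero to $W$. By the decomposition of $EE^{(b-1)}$ in (U3), the map $V\to W$ is onto. Its kernel thus has basis $\rho x^k$ for $b\le k\le b-\ell$. This kernel pairs perfectly with the $x^k\kappa$ for $0\le k\le-\ell$, which proves the claim. ∎

**Corollary 5.4.** *We have $E^{(s)}\tau\approx\Theta_{-s}$, $\ \mathcal T_i(F)\approx E[-1]$ and $\mathcal T_i(E)\approx F[1]$.*

*Proof.* By Proposition 5.3, $E^s$ is a sum of $s!$ shifts of $\Theta_{-s}\tau^{-1}$. It is also a sum of $s!$ shifts of the indecomposable $E^{(s)}$. Krull–Schmidt gives the first claim.

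For $\mathfrak{sl}_2$, consider the symmetry that reverses horizontal composition and exchanges $E$ with $F$ [La]. It takes $\Theta_\ell1_n$ to $1_n\Theta_\ell[n+\ell]$. Applied to $E\tau\approx\Theta_{-1}$, it gives $\tau F\approx\Theta_{-1}[-1]$. Hence $\tau F\approx E\tau[-1]$. The last claim follows by taking adjoints. ∎

### 5.3. The cohomology of $C_r$

View the terms of $C_r$ as projective modules over the KLR algebra, without bubbles. Composition becomes the induction product $\circ$, which is exact [KL1, KL2]. For a module $M$ and a projective module $Z$, write $M(Z)=\mathrm{HOM}(Z,M)$.

**Lemma 5.5.** *The complex $C_r$ resolves a module $M_r$ that vanishes on all words except $F^rF_j$. The space $M_r(F^{(r)}F_j)$ is free over $\Bbbk[z]$, with basis $\mathrm S_\nu$ for $\nu\in P(r,m-r)$.*

*Proof.* First consider a word $ZF$. By the KLR basis theorem,
$$\mathrm{HOM}(ZF,F^{(r-p)}F_jF^{(p)})=A_p\oplus B_p,$$
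where
$$A_p\cong\mathrm{HOM}(Z,F^{(r-p)}F_jF^{(p-1)})[x],\qquad B_p\cong\mathrm{HOM}(Z,F^{(r-p-1)}F_jF^{(p)})[x].$$
In $A_p$, the last strand merges into the right factor. In $B_p$, it crosses $F_jF^{(p)}$ and merges into the left factor. Since a merge followed by a split is a crossing, $\mathsf d$ maps $A_p$ isomorphically onto $B_{p-1}$. So $C_r(ZF)$ is acyclic.

It remains to evaluate at $F^{(r)}F_j$. Put
$$S=\Bbbk[z][x_1,\dots,x_r]^{S_r},\qquad L=S[y]\Big/\prod_k(y-x_k).$$
The basis theorem gives
$$\mathrm{HOM}(F^{(r)}F_j,F^{(t)}F_jF^{(r-t)})\cong\Bbbk[z][x_1,\dots,x_r]^{S_t\times S_{r-t}}\cong\textstyle\bigwedge^t_SL.$$
Here $f_1\wedge\dots\wedge f_t$ corresponds to $\partial_{w_0}(f_1(x_1)\cdots f_t(x_t))$, where $\partial$ denotes Demazure operators. This matches the monomial basis with the Schur basis. The differential is
$$f\mapsto\pm\,\partial_1\cdots\partial_t\big(Q_{ij}(x_{t+1},z)f\big),$$
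which is the wedge product with $\pm Q_{ij}(y,z)$. We therefore have the Koszul complex of the $r$ coordinates of $Q_{ij}(y,z)$ in the free $S$-module $L$.

Modulo $z$, this element is a unit times $y^m$. So the quotient of $S$ by $z$ and these coordinates is $H^*(\mathrm{Gr}(r,m);\Bbbk)$. It is finite dimensional, with basis the $\mathrm S_\nu$. Hence these $r+1$ homogeneous elements form a regular sequence in $S$, in any order. Exactness and freeness follow. ∎

**Corollary 5.6.** *Let $Y$ be a bounded below complex with terms in $\mathcal A$.*

1. *For $s<r$, the complex of functors $\mathsf R_s(C_rY)$ is contractible.*
2. *The map $\bigoplus_{\nu\in P(r,m-r)}\mathsf h(Y)[z]\to\mathsf R_r(C_rY)$ that places $\mathrm S_\nu$ on $F^{(r)}$ and $z$ on $F_j$ is a homotopy equivalence.*
3. *For $s<r$ and $X\in\mathcal A$, we have $\mathrm{HOM}^*(D_r,F^{(s)}F_jX)=0$.*

*Proof.* First let $Y$ be a single object. The complexes in (1) and (2) are bounded complexes of projective functors. So it suffices to compute cohomology after evaluating at each $X$.

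By adjunction we may assume $Y=1$, and by $(*)$ we may assume $X=F^aE^b$. A second adjunction reduces us to $X=F^a$ and $Y=F^b$. The cohomology is then
$$(M_r\circ F^b)(F^{(s)}F_jF^a)\otimes\Pi,$$
in degree zero. A shuffle of $F^rF_j$ with $F^b$ has at least $r$ letters before $F_j$, with equality only for the trivial shuffle. This proves (1) and (2) for a single object.

In general, the complex in (1) and the cone in (2) are total complexes whose columns are contractible and uniformly bounded. For a columnwise contraction $H$, the map $\mathsf dH+H\mathsf d$ is unipotent in each degree, hence invertible.

Statement (3) reduces in the same way to $\mathrm{HOM}^*(D_rF^b,F^{(s)}F_jF^a)=0$. This follows from (1) by turning KLR diagrams upside down. ∎

### 5.4. The value on $F_j$

**Proposition 5.7.** *We have $\mathcal T_i(F_j)\approx C_m$. The dot on $F_j$ corresponds to the dot on the $j$-strand of $C_m$.*

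*Proof.* Corollary 5.4 and Lemma 5.1 give
$$\mathsf R_s(\tau F_j)\cong\mathsf R_0(E^{(s)}\tau F_j)\simeq\mathsf R_0(\Theta_{-s}F_j)\cong\mathsf h(\Theta_{m-s})[z]. \tag{5.2}$$
For $s<m$, this is contractible by Proposition 5.2. For $s=m$, it is $\mathsf h(\tau)[z]$. In that case the equivalence is induced by the map $g_0\colon F^{(m)}F_j\tau\to\tau F_j$ adjoint to
$$F_j\tau\xrightarrow{\ \chi\ }\Theta_{-m}F_j\simeq E^{(m)}\tau F_j.$$

By (5.2) and Yoneda's lemma, $\mathrm{HOM}^*(F^{(s)}F_jF^{(m-s)}\tau,\tau F_j)=0$ for $s<m$. So $g_0$ extends to a map
$$g\colon C_m\tau\to\tau F_j,$$
uniquely up to homotopy. Since $g_0$ commutes with $z$, the map $g$ commutes with $z$ up to homotopy.

Let $K$ be the cone of $g$. Comparing (5.2) with Corollary 5.6 shows that $\mathsf R_s(K)$ is contractible for every $s\le m$.

Fix $N$, and work modulo the ideal $\mathcal J\subset\mathcal I_N$ of maps that factor through some $ZE^N$. By (3.1),
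$$\mathrm{HOM}(F^{(s)}F_jX,K)/\mathcal J=\operatorname{coker}\big(\mathsf R_s(K)(XF^NE^N)\to\mathsf R_s(K)(X)\big).$$
This complex is contractible, because the contraction of $\mathsf R_s(K)$ is natural in $X$. By $(*)$, the complex $\mathrm{HOM}(M,K)/\mathcal J$ is acyclic for every $M\in\mathcal M$.

Modulo $\mathcal J$ the complex $K$ is bounded, since $E$ commutes with $F_j$. Its terms lie in $\mathcal M$, so its endomorphism complex is acyclic. Thus $K$ is contractible in every $\mathcal V_N$, and Lemma 3.3 applies. ∎

### 5.5. The value on $D_r$

**Proposition 5.8.** *For $0\le r\le m$, we have $\mathcal T_i(D_r)\approx C_{m-r}$.*

*Proof.* We use induction on $r$, starting from Proposition 5.7. Put $t=m-r$ and $D=\mathcal T_i(D_r)$.

By Corollary 5.4 and Krull–Schmidt, $\mathcal T_i(F^{(p)})\approx E^{(p)}[-p]$. So $D$ lies in $K^b(\mathcal M)$. The projection of $D_r$ onto its first term gives a map $D\to E^{(r)}C_m$. Its cone is an iterated extension of shifts of $E^{(p)}C_mE^{(r-p)}$ with $p<r$.

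By adjunction and Corollary 5.6(1), for $X,Y\in\mathcal A$ we have
$$\mathrm{HOM}^*(F^{(s)}F_jX,E^{(p)}C_mY)=0\qquad\text{if }s+p<m.$$
Hence $\mathrm{HOM}^*(F^{(s)}F_jX,D)=0$ for $s<t$. Using (U3) and Corollary 5.6(2), we also get
$$\mathrm{HOM}^*(F^{(t)}F_jX,D)\cong\mathrm{HOM}^*(F^{(r)}F^{(t)}F_jX,C_m)\cong\bigoplus_{\nu\in P(t,r)}\mathrm{HOM}(X,1)[z]. \tag{5.3}$$
Let $g_0\colon F^{(t)}F_j\to D$ correspond to the composite $F^{(r)}F^{(t)}F_j\to F^{(m)}F_j\to C_m$. Under (5.3), the element $fz^k$ of the summand $\nu$ corresponds to $g_0\circ(\mathrm S_\nu z^kf)$.

As before, $g_0$ extends to a map $g\colon C_t\to D$. Let $K$ be its cone. Define two triangulated subcategories of $K^b(\mathcal M)$, with $X$ ranging over $\mathcal A$:

- $\mathsf A$ is generated by the $F^{(s)}F_jX$ with $s\le t$;
- $\mathsf B$ is generated by the $C_sX$ with $t<s\le m$.

The computations above and Corollary 5.6 give $\mathrm{HOM}^*(\mathsf A,K)=0$ and $\mathrm{HOM}^*(\mathsf A,\mathsf B)=0$. For $s>t$, induction gives
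$$\mathrm{HOM}^*(D,C_sX)\cong\mathrm{HOM}^*\big(D_r,\,D_{m-s}\mathcal T_i^{-1}(X)\big).$$
This vanishes by Corollary 5.6(3), since $m-s<r$ and $\mathcal T_i^{-1}(X)\in K^b(\mathcal A)$. As $C_t\in\mathsf A$, we conclude that $\mathrm{HOM}^*(K,\mathsf B)=0$.

By $(*)$, the categories $\mathsf A$ and $\mathsf B$ generate $K^b(\mathcal M)$ as a thick subcategory. Since $\mathrm{HOM}^*(\mathsf A,\mathsf B)=0$, the object $K$ is a summand of some $K'$ in a triangle $A\to K'\to B$ with $A\in\mathsf A$ and $B\in\mathsf B$. The inclusion $K\to K'$ factors through $A$, and every map $A\to K$ is zero. Hence $K=0$. ∎

### 5.6. Proof of Theorem 1.1(1) and (2)

The complexes in $\mathcal K$ that both $\mathcal T_i$ and $\mathcal T_i^{-1}$ send into $\mathcal K$, up to isomorphism, are closed under composition, shifts, cones, summands and adjoints. They include $F_i$, by Corollary 5.4. They include $F_j$, by the cases $r=0$ and $r=m$ of Proposition 5.8. So $\mathcal T_i$ restricts to a 2-autoequivalence of $\mathcal K$.

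The module $K_0(\mathcal V_N)\otimes\mathbb Q(q)$ is integrable, and $\tau_i$ acts on it by (2.1). By (1.1), the elements $[\mathcal T_iX]$ and $T'_{i,1}[X]$ act on it in the same way. By Lemma 3.2, any finite set of distinct indecomposables remains nonzero and distinct in $\mathcal V_N$ for $N\gg0$. Acting on the class of the identity 1-morphism therefore gives $[\mathcal T_iX]=T'_{i,1}[X]$.

Equation (2.2) now fixes the suppressed shifts. In particular,
$$\mathcal T_i(D_r)\cong C_{m-r}. \tag{5.4}$$
The formulas for $E_i$ and $E_j$ follow by taking adjoints. ∎

## 6. Proof of the braid relations

Suppose that $s_is_j$ has finite order $h$. After exchanging $i$ and $j$ if necessary, either $m=0$, or $a_{ji}=-1$ and $m\in\{1,2,3\}$. In the latter case, (5.4) with the roles of $i$ and $j$ reversed says that
$$\mathcal T_j(F_i)\cong D_1,\qquad\mathcal T_j(C_1)\cong F_i. \tag{6.1}$$

### 6.1. Type $G_2$

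**Lemma 6.1.** *If $m=3$, then $\mathcal T_j(C_2)\cong D_2$.*

*Proof.* The KLR module $F\circ M_1$ is supported on the words $FFF_j$ and $FF_jF$. By the shuffle basis, its restriction to the KLR algebra of $(\alpha_i+\alpha_j,\alpha_i)$ is $M_1\boxtimes F$, generated by a crossing of degree $d_i$. Frobenius reciprocity shows that the lowest degree maps from $M_1\circ F$ to $F\circ M_1$ form a line, spanned by a map
$$f\colon M_1\circ F\langle-d_i\rangle\to F\circ M_1.$$

The cokernel of $f$ is the largest quotient of the projective module $FFF_j$ supported on the word $FFF_j$. By Lemma 5.5, this is $M_2\langle d_i\rangle\oplus M_2\langle-d_i\rangle$. The identity
$$Fy_1-q_i^{-1}y_1F=(q_i+q_i^{-1})y_2$$
shows, on comparing graded dimensions, that $f$ is injective.

Bubbles have positive degree, so in $\mathcal K$ every nonzero map $C_1F\langle-d_i\rangle\to FC_1$ has cone $C_2\langle d_i\rangle\oplus C_2\langle-d_i\rangle$. By mirror symmetry of the KLR algebra, every nonzero map $FD_1\langle-d_i\rangle\to D_1F$ has cone $D_2\langle d_i\rangle\oplus D_2\langle-d_i\rangle$. By (6.1), $\mathcal T_j$ takes a map of the first kind to one of the second kind. Now apply Krull–Schmidt. ∎

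### 6.2. Conjugating a Rickard complex

Let $\tau_w=\cdots\tau_i\tau_j$, with $h-1$ factors, and let $\mathcal T_w$ be conjugation by $\tau_w$. Put $k=j$ if $m=1$, and $k=i$ otherwise.

**Proposition 6.2.** *We have $\mathcal T_w(\tau_i)\cong\tau_k$ in $\widehat{\mathcal K}$.*

*Proof.* Apply $\mathcal T_j,\mathcal T_i,\mathcal T_j,\dots$ to $F_i$ in turn. By (5.4), (6.1) and Lemma 6.1, the results are as follows.

| $m$ | successive images |
|---|---|
| $0$ | $F_i\mapsto F_i$ |
| $1$ | $F_i\mapsto D_1\mapsto F_j$ |
| $2$ | $F_i\mapsto D_1\mapsto C_1\mapsto F_i$ |
| $3$ | $F_i\mapsto D_1\mapsto C_2\mapsto D_2\mapsto C_1\mapsto F_i$ |

So $\mathcal T_w(F_i)\cong F_k$. Since $d_i=d_k$ and $(w\lambda)_k=\lambda_i$, adjunction gives $\mathcal T_w(E_i)\cong E_k$. Krull–Schmidt gives the same for divided powers. Thus $\mathcal T_w$ takes each term $\tau_i^b$ to $\tau_k^b$.

Let $\tau^{\le b}$ be the quotient complex in degrees at most $b$. We construct isomorphisms
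$$f_b\colon\tau_k^{\le b}\to\mathcal T_w(\tau_i^{\le b})$$
compatible with the projections, starting at the first nonzero term. Consider the triangle
$$\tau^{\le b}\to\tau^{\le b-1}\xrightarrow{\ \delta\ }\tau^b[1-b].$$
There are no homotopies between maps with the source and target of $\delta$. So by Lemma 4.1, $\delta$ is nonzero and spans its Hom space. After rescaling the isomorphism $\mathcal T_w(\tau_i^b)\cong\tau_k^b$, the map $f_{b-1}$ therefore intertwines the two connecting maps. It extends to an isomorphism of triangles, which gives $f_b$.

The complex of maps from $\tau_k$ to $\mathcal T_w(\tau_i)$ is the inverse limit, along surjections, of the complexes of maps to $\mathcal T_w(\tau_i^{\le b})$. By the Milnor exact sequence, the $f_b$ lift to a map $f\colon\tau_k\to\mathcal T_w(\tau_i)$. In each $\mathcal V_N$, the map $f$ agrees with $f_b$ for $b\gg0$. So $f$ is invertible by Lemma 3.3. ∎

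The resulting isomorphism $\tau_w\tau_i\cong\tau_k\tau_w$ is the braid relation, and this completes the proof of Theorem 1.2. Conjugations by isomorphic invertible 1-morphisms are isomorphic 2-functors, so Theorem 1.1(3) follows.

### 6.3. Coherence in finite type

For a word $\mathbf b$ in the braid generators and their inverses, let $\tau_{\mathbf b}$ be the corresponding composite. The next argument adapts Rouquier's normalization in [R1].

**Proposition 6.3.** *Let $\mathfrak g$ be of finite type. There are isomorphisms $\gamma_{\mathbf b,\mathbf b'}\colon\tau_{\mathbf b}\to\tau_{\mathbf b'}$, one for each pair of words representing the same braid, that are closed under horizontal and vertical composition.*

*Proof.* Every weight $\mu$ is conjugate to a dominant weight $\Lambda$. The cyclotomic KLR algebras give an integrable 2-representation $\mathcal L$ in which $\mathcal L_\Lambda$ is the category of finite dimensional graded vector spaces [KK, W1]. By invertibility of the $\tau_i$, the category $K^b(\mathcal L_\mu)$ has a unique indecomposable $v_\mu$ up to shifts, and its endomorphism ring is $\Bbbk$.

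Choose isomorphisms from each $\tau_i^{\pm1}v_\mu$ to a shift of $v_{s_i\mu}$. Composing them gives an isomorphism $\theta_{\mathbf b}$ from $\tau_{\mathbf b}v_\mu$ to a shift of $v_{\mathbf b\mu}$. By Theorem 1.2 and invertibility, $\mathrm{Hom}(\tau_{\mathbf b}1_\mu,\tau_{\mathbf b'}1_\mu)$ is a line spanned by an isomorphism. Let $\gamma_{\mathbf b,\mathbf b'}$ be its unique element acting on $v_\mu$ by $\theta_{\mathbf b'}^{-1}\theta_{\mathbf b}$. Both compositions preserve this condition. ∎

## Appendix A. Comparison with the simply-laced 2-functors

We prove Theorem 1.1(4). Let $\mathfrak g$ be simply-laced, so that $Q_{kl}(u,v)=t_{kl}u+t_{lk}v$ for adjacent nodes. Put $\phi=\mathcal T_i^{-1}\circ\mathcal T'_{i,+1}$.

The complexes in Theorem 1.1(2) are those of [ALLR, §4.1]. Choose isomorphisms $\phi(L)\cong L$ for the generating 1-morphisms $L$. We may then regard $\phi$ as a strict 2-endofunctor of $\dot{\mathcal U}$ that fixes all words. We adjust these choices to make $\phi$ the identity.

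**Dots.** By (U2), $\phi$ multiplies each crossing $F_kF_l1_\mu\to F_lF_k1_\mu$ by a scalar $r_{kl}(\mu)$. For $j\ne i$, it fixes the dot $x_j$ on $F_j$, by Proposition 5.7 and [ALLR, §A.1].

Suppose that $i$ has a neighbour $j$. The quadratic relation on $F_jF_i1_\mu$ gives
$$r_{ij}r_{ji}\,(t_{ij}x_i+t_{ji}x_j)=t_{ij}\phi(x_i)+t_{ji}x_j,\qquad\phi(x_i)\in\Pi[x_i].$$
Comparing coefficients of $x_j$ gives $r_{ij}r_{ji}=1$, and then $\phi(x_i)=x_i$. Equivalently, $\mathcal T_i$ takes the dot on $F_i$ to the dot on $E_i$.

The equivalence $\tau F\approx E\tau[-1]$ was constructed for $\mathfrak{sl}_2$. So the case $\mathfrak g=\mathfrak{sl}_3$ proves this last statement for $\mathfrak{sl}_2$, and hence also for isolated nodes.

**Crossings.** The dot slide and quadratic relations now give $r_{kk}=1$ and $r_{kl}r_{lk}=1$. View a coset of the root lattice as the vertex set of the standard cubical decomposition of $\mathbb R^I$. Its edges are the $F_k1_\mu$, and its oriented squares are the crossings with $k\ne l$.

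The cubic relation for three distinct labels says that $r$ is a $\Bbbk^\times$-valued 2-cocycle. Since $\mathbb R^I$ is contractible, $r$ is a coboundary. Rescaling the isomorphisms $\phi(F_k1_\mu)\cong F_k1_\mu$ therefore makes $r=1$.

**Cups and caps.** By (U2), $\phi$ rescales the unit and counit of each rightward adjunction by mutually inverse scalars. Rescaling the isomorphisms $\phi(E_k1_\mu)\cong E_k1_\mu$ removes them. Now $\phi$ also fixes the upward dots and crossings, since these are mates of the downward ones.

By Brundan's theorem [Br], all 2-morphisms are generated by upward dots and crossings, rightward cups and caps, and the entries of the inverses of certain matrices built from these. Hence $\phi$ is the identity. ∎
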